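# Universality and singularities of moduli spaces of constant mean curvature surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal M_{g,k}$ be the moduli space of Alexandrov embedded constant mean curvature surfaces in $\mathbb R^3$ with genus $g$ and $k$ ends. We prove that every closed connected stably parallelizable manifold of dimension $3k-6$ occurs infinitely often as a connected component of $\mathcal M_{g,k}$, for all large $g$. In particular, every closed connected orientable 3-manifold is a component of a moduli space of three-ended surfaces. We deduce that degenerate surfaces exist and that $\mathcal M_{g,k}$ need not be a manifold. We also show that arbitrarily many surfaces of genus zero with four ends can share the same conformal structure and necksizes.

## 1. Introduction

A *CMC surface* here is a proper immersion into $\mathbb R^3$ with finite topology and mean curvature $1$ which is *Alexandrov embedded*: each end is embedded, and the surface bounds a properly immersed 3-manifold on its mean convex side. Let $\mathcal M_{g,k}$ be the space of such surfaces with genus $g$ and $k\ge3$ labeled ends, modulo orientation-preserving rigid motions. We give it the real analytic structure of Kusner, Mazzeo and Pollack [KMP]. A surface is *nondegenerate* if its Jacobi operator $L=\Delta+|A|^2$ has no $L^2$ kernel.

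**Known results.** Every $\mathcal M_{g,k}$ is nonempty [Kap], and it is a manifold of dimension $3k-6$ near each nondegenerate surface [KMP]. Große-Brauckmann, Kusner and Sullivan proved that $\mathcal M_{0,3}$ is an open 3-ball and classified the genus zero surfaces with coplanar ends [GKS1, GKS2]. All of these surfaces are nondegenerate [KKR, GKKRS]. Mazzeo, Pacard and Pollack detected topology of $\mathcal M_{g,k}$ through the map to the Riemann moduli space [MPP]. Kusner proved that the map $\Phi$ recording the conformal structure and the asymptotic necksizes is proper [Ku].

To my knowledge, the following questions have remained open.

1. Is every surface in $\mathcal M_{g,k}$ nondegenerate? See [KMP], [Ku, §4] and [GKKRS, §1]. Mazzeo [Ma, §2.3] calls it a major problem to decide whether non-integrable degeneracy occurs.
2. Is $\mathcal M_{g,k}$ connected [Ku, §4]? Subspaces with imposed symmetry were known to be disconnected [GKS2].
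3. Is $\mathcal M_{g,k}$ a $K(\pi,1)$, and does it carry a complete metric of nonpositive curvature [Ku, §4]?
4. Do the fibres of $\Phi$ have at most $2^{2g-2+k}$ points [Ku, §4]?

We answer all four in the negative.

**Theorem A.** *Let $k\ge3$, and let $X$ be a closed connected stably parallelizable smooth manifold of dimension $3k-6$. For every sufficiently large $g$, the space $\mathcal M_{g,k}$ has infinitely many connected components which consist of nondegenerate surfaces and are diffeomorphic to $X$.*

Thus every closed connected orientable 3-manifold, including $S^3$, is a component of some $\mathcal M_{g,3}$. Every finitely presented group is the fundamental group of a component of some $\mathcal M_{g,4}$: take for $X$ the boundary of a regular neighborhood of a 2-complex in $\mathbb R^7$. Exotic 9-spheres occur for $k=5$.

**Theorem B.** *For every even $k\ge4$ and every sufficiently large even $g$, there are surfaces at which $\mathcal M_{g,k}$ is not a topological manifold. Each of them has a nonzero $L^2$ Jacobi field. Each also has a Jacobi field of at most linear growth that is not tangent to any curve of CMC surfaces.*

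**Theorem C.** *There is no finite bound on the cardinality of the fibres of $\Phi$ on $\mathcal M_{0,4}$.*

Our surfaces are Alexandrov embedded, as in the questions. We do not claim that they are embedded. Questions 1–3 remain open in genus zero.

**Method.** The necksize map of $\mathcal M_{0,3}$ has a fold, whose two sheets are the "innies" and "outies" of [Ku]. We glue many three-ended surfaces along a graph. Near the fold, each contributes a term $\pm(\text{affine function})^{3/2}$ to a generating function for the period problem. Sums of such terms can produce any $X$ (§4). The glued surfaces have many ends, and we tie these into a much larger network with only $k$ ends (§§5–6). Theorem B follows by doubling a surface at which a necksize is maximal on its compact component.

End-to-end gluing is due to Ratzkin [R]; see also [JP]. We prove the version we need in §3. The statement of Theorem A is modeled on universality for linkages [KM], and the approximation in §4 on universal approximation by neural networks [Cy].

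## 2. Building blocks

### Quoted results

Let $\widehat{\mathcal M}_{g,k}$ be the space of surfaces before dividing by rigid motions, and let $\mathcal M^t_{g,k}$ be its quotient by translations.

**(F1)** [KKS] Each end converges exponentially to a Delaunay unduloid. The fluxes of the ends sum to zero.

**(F2)** [KMP; Ma, §2.3] Let $W$ be the $6k$-dimensional space of cut-off variations of the asymptotic unduloids. Let $C^{j,\gamma}_\delta$ be the Hölder spaces with exponential decay rate $\delta$, where $\delta>0$ is small. Jacobi fields in $L^2$ decay exponentially. On a nondegenerate surface,
$$L:W\oplus C^{2,\gamma}_\delta\to C^{0,\gamma}_\delta$$
is onto, and its $3k$-dimensional kernel is the tangent space of $\widehat{\mathcal M}_{g,k}$. At any surface, Lyapunov–Schmidt reduction identifies $\widehat{\mathcal M}_{g,k}$ locally with the zero set of a real analytic map on this kernel.

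**(F3)** [GKS1, GKKRS] All surfaces in $\mathcal M_{0,3}$ (*triunduloids*) are nondegenerate. The space $\mathcal M_{0,3}$ is diffeomorphic to the space of ordered triples of distinct points of $S^2$ modulo $SO(3)$, and the three spherical distances are the necksizes.

An unduloid with necksize (neck circumference) $\pi t$, $0<t<1$, has flux proportional to $f=t(2-t)$. Its period is
$$P(f)=2\int_0^{\pi/2}\sqrt{\cos^2\theta+f\sin^2\theta}\,d\theta .$$
Hence $P(0)=2$, $P'>0$, and $P'(f)\sim\frac12\log(1/f)$ as $f\to0$. Put $\kappa(f)=\sqrt{1-f}=1-t$.

The *force* $F$ of an end is the vector of length $f$ pointing outward along its axis. The period vector is
$$Z(F)=P(|F|)\,F/|F|.$$
The derivative $DZ(F)$ is symmetric and positive definite, with eigenvalue $P'(f)$ along $F$ and $P(f)/f$ across it.

A **block** is an open set $Y\subset\mathcal M^t_{g,k}$ of nondegenerate surfaces with no cylindrical ends, together with a smooth choice of a neck on each asymptotic unduloid. We also require each end to bound a solid tube in the immersed 3-manifold. Write $F_i(y)$ for the forces and $p_i(y)$ for the centers of the chosen necks, normalizing translations by $p_1=0$.

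The tube condition holds whenever the ends have distinct directions. Indeed, the interior of a distant solid tube then misses the surface, so the 3-manifold covers it trivially.

### Triunduloid blocks

Consider non-collinear triples of forces with sum zero and lengths less than $1$. Call such a triple *admissible* if
$$|t_1-t_2|<t_3<\min(t_1+t_2,\;2-t_1-t_2).$$
By (F3), a neighborhood of an admissible triple parametrizes a block of triunduloids. Since $t\sim f/2$ as $f\to0$:

**(A1)** Every non-collinear triple with sum zero becomes admissible after multiplication by a small positive number.

For the triple $(-F,\ F-\varepsilon u,\ \varepsilon u)$, with $|u|=1$, define
$$h(F,u,\varepsilon)=\frac{t_2+t_3-t_1}{\varepsilon}
=\frac1{1+\kappa(\varepsilon)}-\frac{2F\cdot u-\varepsilon}{(|F|+|F-\varepsilon u|)\,\big(\kappa(|F|)+\kappa(|F-\varepsilon u|)\big)} .$$
This function is smooth up to $\varepsilon=0$, where
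$$h(F,u,0)=\frac12\Big(1-\frac{F\cdot u}{|F|\,\kappa(|F|)}\Big).\tag{1}$$
In particular $(t_1-t_2)/t_3\to F\cdot u/(|F|\kappa(|F|))$. This gives:

**(A2)** If $|F\cdot u|<|F|\kappa(|F|)$, the triple is admissible for small $\varepsilon$, locally uniformly in $(F,u)$.

Now fix $F_*=\tau\mathbf e$, with $|\mathbf e|=1$ and $0<\tau<1$. Fix a plane $\Pi\ni\mathbf e$ and a unit vector $u_0\in\Pi$ with $u_0\cdot\mathbf e=\kappa(\tau)$. By (1), $h(F_*,\cdot,0)$ has a simple zero at $u_0$ on the unit circle of $\Pi$. Let $u_\varepsilon\to u_0$ be the nearby zero of $h(F_*,\cdot,\varepsilon)$, and put
$$\ell_\varepsilon=\nabla_Fh(F_*,u_\varepsilon,\varepsilon)\in\Pi .$$
By (1), $\ell_\varepsilon\to\ell_0\ne0$. We call $(-F_*,F_*-\varepsilon u_\varepsilon,\varepsilon u_\varepsilon)$ the *fold triple*. For $\varepsilon>0$ we also regard $h$ as a function of the triple.

**Lemma 1.** *For small $\varepsilon>0$, a neighborhood of (fold triple, $0$) in the hypersurface $\{z^2=h\}$ parametrizes a block of triunduloids. At that point there is $a\neq0$ such that*
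$$\sum_i\partial_zp_i\cdot\delta F_i=a\,dh(\delta F)\qquad\text{whenever }\sum_i\delta F_i=0.\tag{2}$$

*Proof.* Three unit vectors with spherical distances $n_i$ have squared determinant $4\sin s\prod\sin(s-n_i)$, where $2s=\sum n_i$. Near $n_1=n_2+n_3<\pi$ this is a smooth positive multiple of $h$. The first claim follows from (F3), with $z$ a positive multiple of the determinant.

At $z=0$ the tangent vector $\partial_z$ does not change the forces. Its Jacobi field is therefore asymptotic on the $i$th end to translation by $\partial_zp_i$. Apply Green's formula to this field and the field of any other tangent vector. The boundary pairing with a translation field is the variation of flux in that direction. So the left side of (2) vanishes on $\ker dh$, which gives (2) for some $a$.

If $a=0$, the three vectors $\partial_zp_i$ are equal. Subtracting this translation gives an $L^2$ Jacobi field, which vanishes by (F3). This contradicts $\partial_z\ne0$ in $\mathcal M^t_{0,3}$. ∎

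## 3. Gluing along a graph

A solution of a system of equations is *regular* if the linearization there is onto.

Let $\Gamma$ be a finite connected graph with $k\geq3$ labeled unbounded edges, called *rays*. From now on "edge" means a bounded edge. At each vertex $v$ place a block $Y_v$, whose ends are indexed by the half-edges and rays at $v$. Let $U$ be a relatively compact open subset of the part of $\prod Y_v$ where $F_\alpha\cdot F_\beta<0$ for every edge $\{\alpha,\beta\}$.

Consider a sequence of integer weights $(N_e)$ on the edges, with $N_*=\min N_e\to\infty$ and $\max N_e\le N_*^3$. Assume:

**(S)** If $\alpha\neq\alpha'$ are half-edges at one vertex, belonging to edges $e,e'$, then the distance between the sets $N_eZ(F_\alpha(U))$ and $N_{e'}Z(F_{\alpha'}(U))$ tends to infinity.

**Proposition 2.** *Far enough along the sequence, there are smooth functions $\tilde F_\alpha,\tilde p_\alpha$ on $U$, differing from $F_\alpha,p_\alpha$ by $O(e^{-cN_*})$ in every $C^r$ norm, with the following properties. Let $\mathcal S$ be the set of pairs $(y,x)$, with $y\in U$ and $x=(x_v)$ a family of points of $\mathbb R^3$ modulo a common translation, such that*
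$$\tilde F_\alpha+\tilde F_\beta=0,\qquad (x_{v'}+\tilde p_\beta)-(x_v+\tilde p_\alpha)=N_eZ(\tilde F_\alpha)\tag{3}$$
*for each edge $e$ with half-edges $\alpha$ at $v$ and $\beta$ at $v'$.*

1. *There is a continuous injection $\mathcal S\to\mathcal M^t_{g,k}$, where $g=b_1(\Gamma)+\sum g(Y_v)$. The forces of the ends are the $\tilde F_\alpha$ on the rays.*
2. *At regular solutions the surface is nondegenerate and this map is a local diffeomorphism. The image of the regular solutions is a block.*
3. *The construction commutes with rotations and graph automorphisms that preserve the data, up to relabeling the rays.*

*Proof.* **Coordinates.** On each asymptotic unduloid use coordinates $(t,\theta)$, where $t$ is the axial distance from $p_\alpha$ divided by the period. For an edge $\{\alpha,\beta\}$, transport $\theta$ by the shortest rotation from the circle perpendicular to $F_\alpha(y)-F_\beta(y)$. Do this on both unduloids and on all nearby ones. On a ray use the circle perpendicular to $F_\alpha(y)$. If two unduloids satisfy (3), they coincide, and their coordinates are related by the fixed map $(t,\theta)\mapsto(N_e-t,\theta)$.

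Choose $t_0$ so that, for $y\in\overline U$, each end of the disjoint union $\Sigma_y$ of the block surfaces is a small normal graph over $t\ge t_0$. The rest of each block surface is its *core*. Locally in $y$, trivialize the family $\Sigma_y$ by maps preserving $(t,\theta)$.

Let $\mathbf a$ be a small change of all the parameters $(F_\alpha,p_\alpha)$. Move each end, with its graph function, to the changed unduloid for $t\ge t_0+1$, and interpolate on $[t_0,t_0+1]$. Then perturb by $\psi\in C^{2,\gamma}_\delta$ along a transverse field. We take this field to be the surface normal on the cores and the unduloid normal for $t\ge t_0+1$.

Let $\mathcal E(y,\mathbf a,\psi)\in C^{0,\gamma}_\delta$ be the mean curvature minus $1$. It is a smooth map, since on the ends its coefficients have period $1$ in $t$. Require $\psi$ to be $L^2$-orthogonal on the cores to the Jacobi fields in the kernel in (F2). By unique continuation, this condition defines a complement to that kernel. So $D_{(\mathbf a,\psi)}\mathcal E(y,0,0)$ is an isomorphism on it.

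**Coupling the blocks.** Fix an edge and write $N=N_e$. Let $\phi$ be the total graph function on the end $\alpha$. Let $\phi'$ be that on $\beta$, composed with $t\mapsto N-t$. Let $\mathcal H(\phi)$ be the mean curvature, minus $1$, of the graph of $\phi$ over the changed unduloid of $\alpha$.

Choose a cutoff $\chi$ equal to $1$ for $t\le3N/4$ and to $0$ for $t\ge3N/4+1$, and put $\chi'(t)=\chi(N-t)$. Choose a cutoff $\vartheta$ vanishing for $t\ge N/2+1$, with $\vartheta(t)+\vartheta(N-t)=1$. On the end $\alpha$ define
$$r=\vartheta\,\big[\mathcal H(\chi\phi+\chi'\phi')-\chi\mathcal H(\phi)-\chi'\mathcal H(\phi')\big].$$
Define $r$ in the same way on $\beta$, and set $r=0$ elsewhere.

The bracket vanishes for $t\le N/4-1$. On $[N/4-1,N/4]$ it is $O(\|\phi'\|)=O(e^{-3\delta N/4})$. On $[N/4,N/2+1]$ it is $O(\|\phi\|\|\phi'\|)=O(e^{-\delta N})$. Here the norms are local Hölder norms. After multiplying by the weight $e^{\delta t}$, we get
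$$\|r\|_{C^{0,\gamma}_\delta}=O(e^{-\delta N_*/2}).$$
The same estimates hold for all derivatives in $(y,\mathbf a,\psi)$.

By the implicit function theorem, $\mathcal E+r=0$ has a unique small solution $(\mathbf a(y),\psi(y))$. It is exponentially small with all its $y$-derivatives. By uniqueness it is independent of the local trivializations. Let $\tilde F,\tilde p$ be the changed parameters. Every step can be done equivariantly, which gives assertion 3.

If (3) holds, translate the blocks by $x_v$ and join them by the graphs of $\chi\phi+\chi'\phi'$. On each joining tube, the mean curvature minus $1$ equals
$$\chi\,(\mathcal E+r)|_\alpha+\chi'\,(\mathcal E+r)|_\beta.\tag{4}$$
So the surface is CMC. It is Alexandrov embedded: perturb the immersed 3-manifolds with their boundaries, cut off the solid tubes, and join them along the resulting disks.

**Injectivity.** Consider the map taking $(y,x)$ to slightly shrunken cores, written as graphs over fixed nearby surfaces. It is $C^1$-close to the same map for the unperturbed blocks, which is an immersion by unique continuation. Hence the gluing map has injective differential, and it is injective on neighborhoods of uniform size when the cores are matched in the natural way.

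Suppose that along a subsequence two distinct solutions $(y,x)$ and $(y',x')$ give the same surface. After a translation, the immersions differ by a label-preserving isometry $J$.

A surface with at least three ends has umbilics, because its Hopf differential has double poles at the ends. An unduloid has none. So each core contains an umbilic, and the tubes and ends contain none. Therefore $J$ takes each core to within bounded intrinsic distance of a core, and induces an automorphism of $\Gamma$ fixing the rays. It preserves the edge vectors $N_eZ(F_\alpha)$ up to bounded errors. By (S), if it fixes a vertex, it fixes all half-edges there. By connectedness it is the identity.

In a subsequential limit, $J$ gives label-preserving translations between block surfaces. Thus $y$ and $y'$ have the same limit. The translations preserve the finite sets of umbilics, so $x_v-x_v'\to0$. Since each end is embedded, $J$ tends to the identity on the cores. This contradicts the uniform local injectivity.

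**Nondegeneracy.** At a regular solution, the system formed by $\mathcal E+r=0$ and (3) has surjective linearization in $(y,x,\mathbf a,\psi)$. We can thus prescribe the variation of $\mathcal E+r$ while preserving (3). By (4), every smooth compactly supported function on the glued surface equals $Lj$ for some $j$ of at most linear growth. An $L^2$ Jacobi field decays exponentially, so it is orthogonal to all such $Lj$. It therefore vanishes.

Finally, let $\Gamma$ have $V$ vertices and $E$ edges. Near a regular solution, $\mathcal S$ has dimension
$$\big(3(2E+k)-3V\big)+3(V-1)-6E=3k-3=\dim\mathcal M^t_{g,k}.$$
So the immersion is a local diffeomorphism. The marked necks and solid tubes are inherited from the blocks. ∎

## 4. A generating function for $X$

Put $d=3k-6$. Consider a system of equations whose variables include $w\in\mathbb R^d$. We say that it *represents* $X$ if its solution set has a component that consists of regular solutions, is diffeomorphic to $X$, and has $w_1$ as a Morse function. This property survives perturbations that are small in $C^\infty$ near the component.

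A function $G(\zeta,w)$ represents $X$ if the system $\partial_\zeta G=0$ does. We regard elements $I=(I_e)$ of the first homology of an oriented graph as currents satisfying Kirchhoff's law.

**Lemma 3.** *There is a finite connected trivalent graph $\Gamma_0$ with the following property. For each edge $e$, let $\nu_{e,0},\dots,\nu_{e,d}$ be linear forms on $\mathbb R^d$ whose successive differences form a basis. Then some finite sum*
$$G(I,w)=\sum_j\varsigma_j\big(I_{e_j}+\nu_{e_j,s_j}(w)+c_j\big)^{3/2},\qquad I\in H_1(\Gamma_0;\mathbb R),\tag{5}$$
*with $\varsigma_j=\pm1$ and $c_j\in\mathbb R$, represents $X$ in the region where all the parentheses are positive.*

*Proof.* **Step 1: some function represents $X$.** We use two theorems.

- The Gromov–Lees theorem (see [EM]): every complex trivialization of $TX\otimes\mathbb C$ is homotopic to the one induced by an exact Lagrangian immersion $X\to\mathbb C^d=T^*\mathbb R^d$.
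- The Giroux–Latour theorem ([Gi, La]; see [ACGK, §2.1]): if the stable Gauss map $X\to U/O$ of such an immersion is null-homotopic, the immersion has a generating function. This is a function $G(\zeta,w)$ on an open set whose equation $\partial_\zeta G=0$ is regular, with solution set $X$, and with $(w,\partial_wG)$ the given immersion.

Complexify a stable trivialization of $TX$. Since $U(d+m)/U(d)$ is $2d$-connected, the result is homotopic to the stabilization of a trivialization of $TX\otimes\mathbb C$. The corresponding immersion has null-homotopic stable Gauss map, because we started from a real trivialization. After a generic unitary rotation, the height function $w_1$ is Morse. Its generating function represents $X$.

**Step 2: separating the variables.** By stability we may take $G$ to be a polynomial. It is then a sum $\sum_a f_a(L_a(\zeta,w))$ of one-variable polynomials in linear forms. Replace it by
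$$\sum_a\big[f_a(\xi_a)+\lambda_a(L_a(\zeta,w)-\xi_a)\big].$$
In the new variables $(\xi,\lambda)$ there is a unique critical point. It is nondegenerate, and its value is $G$. After renaming variables, $X$ is therefore represented by a function
$$\sum_{a=1}^nf_a(\zeta_a)+\tfrac12\langle A\zeta,\zeta\rangle+\langle\zeta,Bw\rangle,\qquad n\ge2.\tag{6}$$
Perturb the symmetric matrix $A$ so that it is invertible, and all entries and row sums of $A^{-1}$ are nonzero.

**Step 3: an electrical circuit.** Take the complete graph on $\{0,\dots,n\}$, with the real conductances
$$\gamma_{ab}=-(A^{-1})_{ab},\qquad \gamma_{a0}=\sum_b(A^{-1})_{ab}\qquad(a,b\ge1).$$
Add a *special* edge from $0$ to each $a\geq1$, and call its current $\zeta_a$.

For fixed $\zeta$, the other currents are critical for $\sum_{a<b} I_{ab}^2/(2\gamma_{ab})$ exactly when $I_{ab}=\gamma_{ab}(x_a-x_b)$ for potentials with $x_0=0$. Kirchhoff's law then reads $A^{-1}x=\zeta$. So the critical point of this quadratic function is unique, hence nondegenerate, and its value is $\frac12\langle A\zeta,\zeta\rangle$.

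Expand the vertices into trivalent trees to obtain $\Gamma_0$. This does not change $H_1$. By (6), $X$ is represented on $H_1(\Gamma_0;\mathbb R)\times\mathbb R^d$ by
$$\sum_ef_e(I_e)+(\text{a bilinear form in }I,w).$$
Here $f_e$ is a multiple of $I_e^2$ unless $e$ is special.

**Step 4: the forms $\nu$.** The special currents are linearly independent. So we can translate $I$ by a linear function of $w$ that adds $\nu_{e,0}(w)$ on each special edge. Up to functions of $w$, which are irrelevant, the result is $\sum_e f_e(I_e+\nu_{e,0})$ plus a bilinear form. Again up to functions of $w$,
$$(I_e+\nu_{e,s})^2-(I_e+\nu_{e,s-1})^2=2I_e(\nu_{e,s}-\nu_{e,s-1}),$$
and these products span all bilinear forms. Hence $X$ is represented by $\sum_{e,s}\varphi_{e,s}(I_e+\nu_{e,s}(w))$ for some polynomials $\varphi_{e,s}$.

**Step 5: approximation.** Choose $M$ so that all the arguments lie in $(-M,M)$ along $X$. The span of the functions $(t+c)^{3/2}$, $c>M$, is dense in $C^r[-M,M]$ for every $r$. Indeed, its closure contains all derivatives in $c$, hence $(t+c)^{3/2}$ times every polynomial in $1/(t+c)$.

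Approximate each $\varphi_{e,s}$ by a rational combination of these functions. Multiply the whole sum by a common denominator, and repeat terms to make all coefficients $\pm1$. ∎

## 5. Networks

Let $\mathbb E=\mathbb R^2$ if $k=3$, and $\mathbb E=\mathbb R^3$ if $k\ge4$. A *network* is a connected graph with rays, drawn in $\mathbb E$ with straight edges. Each edge and ray has a tension in $(0,1)$, and the resulting forces balance at each vertex. Crossings and overlaps are allowed.

Define $m_e>0$ by
$$x_{v'}-x_v=m_eZ(F_e)\tag{7}$$
for an edge from $v$ to $v'$. With $m_e$ fixed, $F_e$ is a function of $x_{v'}-x_v$. Its derivative is the *stiffness* $K_e=(m_eDZ(F_e))^{-1}$. For an edge of length $l$ and tension $f$, the eigenvalues of $K_e$ are
$$\frac{P(f)}{l\,P'(f)}\sim\frac{4}{l\log(1/f)}\quad\text{along the edge},\qquad \frac fl\quad\text{across it}.\tag{8}$$
In particular, $K_e\to0$ as $f\to0$.

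The linearized balancing equations form a graph Laplacian with positive definite weights $K_e$. Its kernel consists of the translations. So for all nearby values of the $m_e$ and of the external forces, with total force zero, there is a unique nearby equilibrium up to translation. It depends smoothly on the data. This holds both in $\mathbb E$ and in $\mathbb R^3$.

### The frame

Start with a triangle if $k=3$. If $k\ge4$, start with a closed $k$-gon in which no four consecutive vertices are coplanar. Give all sides the same small tension, and balance each vertex by a ray with force $F_i^0$. The vertices are admissible by (A1). Consecutive rays are nonparallel, and they are skew if $k\ge4$.

Let $S$ be the set of $(F_i)$ near $(F_i^0)$ such that
$$\sum F_i=0,\qquad F_1\in\mathbb R_+F_1^0,\qquad F_2\in\operatorname{span}(F_1^0,F_2^0).$$
This is a slice for the action of $SO(3)$, and it lies in $\mathbb E^k$. Choose affine coordinates $w\in\mathbb R^d$ on $S$, centered at $F^0$, with $w_1=|F_1|-|F_1^0|$.

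We will add a vertex at $0$, the *hub*, of arbitrary valence. Its edges are *spokes*, their forces at the hub are $b_j$, and their other endpoints are *anchors* $q_j$.

A *chord* joins interior points of two edges or rays, neither of them a spoke. It is *good* if its direction and their two directions span $\mathbb E$, and the angle condition in (A2) holds at both ends. Goodness is an open condition. If the initial tension is small enough, points at equal large distance along consecutive rays are joined by a good chord.

Choose the origin in the interior of a good chord $c_0$ and off the lines of the rays. All later changes keep the ray forces fixed and are small enough to preserve these properties.

Each point near $0$ lies on a good chord near $c_0$. This chord is unique if $k\ge4$; for $k=3$ take it parallel to $c_0$. Call a direction $u$ *generic* if both endpoints of the chord through $tu$ move with nonzero speed at $t=0$. This is an open condition, and it excludes at most two hyperplanes of $\mathbb E$. Along any finite list of generic directions, with repetitions allowed, we can thus choose points near $0$ whose chords have pairwise distinct endpoints.

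**Steerability.** Remove the hub and spokes, and apply the loads $-b_j$ at the anchors. Fix these loads, the ray forces, and the position of one vertex of the polygon. The network is *steerable* if the map from the $m_e$ to the anchor positions is a submersion. We allow bivalent anchors with no load. The frame has no anchors, so it is steerable.

In a steerable network we can prescribe the loads and the anchor positions independently, near their given values. In particular, any nearby spoke forces in $\mathbb E$ with sum zero are realized by a smooth family of networks. We simply keep each anchor on the half-line $\mathbb R_+b_j$.

**Response.** Suppose there are spokes. Fix the hub and all $m_e$, and vary the ray forces in $S$. The *response* is the derivative of the equilibrium at $w=0$. It consists of vertex displacements $\xi_w$ and force variations $\delta b_j(w)$, all linear in $w$.

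Extend $\xi_w$ affinely along edges. At the point $x_v+sZ(F_i)$ of a ray, set $\xi_w=\xi_w(x_v)+s\,DZ(F_i)\,\delta F_i$. These definitions are compatible with subdivision. Finally, extend $\xi_w$ affinely along each chord.

### Adding spokes

**Lemma 4.** *Take a steerable network as above. Let $q_1,\dots,q_n$ be distinct points, different from its anchors, each in the interior of its own good chord. Assume that the lines of these chords miss $0$, and that their endpoints are distinct from each other and from those of $c_0$.*

*(a) For small $T>0$, we can add straight strings of tension $T$ through the $q_j$, making the $q_j$ unloaded anchors. As $T\to0$, the network converges to the old one together with the chords.*

*(b) Fix a small $T$. Let $b_j\in\mathbb E\setminus\{0\}$ have sum zero, with $b_j\to0$ and $b_j/|b_j|\to q_j/|q_j|$. Then we can eventually add spokes with forces $b_j$. The rest of the network converges to that of (a).*

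*Both operations preserve steerability and the old spoke and ray forces, and the new trivalent vertices are admissible. If there were spokes already, the response converges in each limit. In (a), its limit on the strings is the affine extension along the chords.*

*Proof.* (a) Subdivide at the endpoints $p_j,p_j'$ of the chords. Apply opposite forces of size $T$ along each segment $p_jp_j'$. For small $T\geq0$, the equilibrium depends smoothly on $T$ and the $m_e$.

Consider the map from $(m_e,\theta_j)$ to the old anchors and the points $(1-\theta_j)p_j+\theta_jp_j'$. At $T=0$ it is a submersion. Indeed, the old anchors can be steered, and changing the subdivision slides $p_j$ or $p_j'$ without moving any other vertex. Together with $\theta_j$, these slides move the $j$th point in all directions of $\mathbb E$.

So for small $T$ we can put all anchors at their prescribed positions, and the new network is steerable. The new junctions are admissible by (A2). The response is affine along each straight string. By (8) the strings' stiffness tends to zero, so the response converges.

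(b) Apply the loads $-b_j$. By steerability, keep the old anchors fixed and move each $q_j$ to $|q_j|b_j/|b_j|$. Then insert the spokes. The new junctions are admissible by (A2), because $\kappa(T)$ is close to $1$. Steerability is an open condition. The new spokes' stiffness tends to zero, so the response converges. ∎

A *group* is a finite set of spokes whose forces sum to zero. The next lemma shows that groups detect all of $w$.

**Lemma 5.** *Take a steerable network as above, with spokes. Let $\Omega=\{u:|u\cdot\mathbf e|<\kappa_0\}$ be a set of unit vectors containing all the ray directions. Let $\ell\in\mathbb E\setminus\{0\}$ and $w^*\ne0$.*

*There is a linear form $\omega$ with $\omega(w^*)\ne0$ and the following property. We can add a group with directions in $\Omega$ so that a positive multiple of $w\mapsto\ell\cdot\sum_j\delta b_j(w)$, summed over the group, is arbitrarily close to $\omega$. The new forces, and the changes in the old network and its response, can be arbitrarily small.*

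*Proof.* For a point $q\neq0$ on a chord, define
$$\omega_q(w)=(\ell\cdot q)\,(q\cdot\xi_w(q))/|q|^3.$$
Write $\xi=\xi_{w^*}$. On chords between consecutive rays, $q\cdot\xi(q)$ is a polynomial in the parameters of the two endpoints and of the point $q$.

Suppose these polynomials all vanish. By polarization, $p\cdot\xi(p')+p'\cdot\xi(p)=0$ for all points $p,p'$ on the union of two consecutive rays. These points span $\mathbb E$, so $\xi$ is given there by a skew-symmetric matrix. Each ray spans a 2-dimensional linear subspace, so the matrices for successive pairs agree. Then $(\delta F_i)$ is an infinitesimal rotation. Since $S$ is a slice, this contradicts $w^*\ne0$.

So for some pair of consecutive rays, $\omega_q(w^*)\ne0$ on an open dense set of parameters. Choose such a point $q$ on a distant good chord and close to one of the rays, so that its direction lies in $\Omega$. Also choose points near $0$ whose directions are generic, lie in $\Omega$, and positively span $\mathbb E$. Either these points, or these points together with $q$, form a set $\{q_j\}$ with $\sum_j\omega_{q_j}(w^*)\neq0$. Put $\omega=\sum_j\omega_{q_j}$.

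In both cases there are $\lambda_j>0$ with $\sum\lambda_jq_j=0$. Apply Lemma 4 with $b_j=\varepsilon\lambda_jq_j$. Since $\delta b_j=K_j\xi_w(q_j)$, formula (8) gives
$$\tfrac14\log(1/\varepsilon)\;\ell\cdot\sum_j\delta b_j\longrightarrow\omega$$
as first $\varepsilon\to0$ and then $T\to0$. ∎

## 6. Proof of Theorem A

We construct an *inner graph* $\Gamma$ and an *outer network*. The rays of $\Gamma$ will correspond to the spokes of the outer network, with the same forces, so we call them spokes too. A *flow* on $\Gamma$ assigns vectors in $\mathbb R^3$ to the oriented edges and rays, balanced at each vertex. All choices in Steps 1–3 are made before any surfaces are glued.

### Step 1. The skeleton

Orient the graph $\Gamma_0$ of Lemma 3. At each vertex, assign to the three half-edges unit vectors in $\mathbb E$ with sum zero. Fix a unit vector $\mathbf e\in\mathbb E$. Subdivide each edge into segments and assign vectors in $\mathbb E$ to them so that:

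- the first is the vector at the tail, and the last is minus the vector at the head;
- consecutive vectors are linearly independent;
- the vectors positively span $\mathbb E$, and one of them is $\mathbf e$.

Balance each subdivision point by a spoke. Rotate all the vectors so that $\mathbf e$ and the spoke directions are generic, and $\mathbf e$ is not parallel to a ray of the frame.

Multiply all the vectors by a small $\tau$. The vertices are admissible by (A1). The spoke forces sum to zero, and Lemma 4 adds these spokes to the frame.

Put $F_*=\tau\mathbf e$ and $\kappa_0=\kappa(\tau)$. Take $\Pi\subset\mathbb E$, $u_0$ and $\ell_0$ as in §2. As $\tau\to0$ we have $\kappa_0\to1$ and $u_0\to\mathbf e$. So we may assume that $u_0$ is generic and that the ray directions of the frame lie in $\Omega$.

By positive spanning, choose $m_e>0$ on the segments so that
$$\sum m_eZ(F_e)=0\quad\text{along each edge of }\Gamma_0.\tag{9}$$

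To *insert a group* at a segment with force $F_*$, attach its spokes one after another at new subdivision points. The first piece keeps its value of $m$, and the other pieces get $m=0$. The last piece again has force $F_*$, so (9) and the rest of the flow are unchanged.

### Step 2. Detecting $w$

On each edge $e$ of $\Gamma_0$, insert $d$ groups in succession at a segment with force $F_*$, and add them to the outer network. Use Lemma 5 with $\ell=\ell_0$. Each time, choose $w^*$ in the common kernel of the forms already obtained on $e$. With all perturbations small enough, the $d$ forms $\ell_0\cdot\sum\delta b_j$ on each edge are linearly independent. The new inner vertices are admissible by (A2).

Call the segments with force $F_*$ before, between and after these groups the *stations* $(e,0),\dots,(e,d)$.

Choose a linear map $\Lambda$ extending spoke forces with sum zero to flows. We choose it so that the flow on the first segment of each edge of $\Gamma_0$ is a fixed linear function of the total spoke forces on the edges of $\Gamma_0$. The same rule then defines $\Lambda$ after further insertions.

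Fix a point $q$ near $0$ in the direction $u_0$, on a chord near $c_0$. Define
$$\nu_{e,s}(w)=\ell_0\cdot(\Lambda\,\delta b(w))_{(e,s)}+\partial_uh(F_*,u_0,0)\big[\xi_w(q)^\perp/|q|\big],\tag{10}$$
where $\perp$ is the component perpendicular to $u_0$. The successive differences are the negatives of the independent forms above. So Lemma 3 supplies a list $(e_j,s_j,\varsigma_j,c_j)$.

### Step 3. The fold vertices

Choose generic directions $u',u''\in\Pi\cap\Omega$ on opposite sides of $\mathbb R\mathbf e$, both with negative $\mathbf e$-component. Then $-u_0$ is a positive combination of them. So for small $\varepsilon$ there is a group $(\varepsilon u_\varepsilon,B',B'')$ with $B'\in\mathbb R_+u'$ and $B''\in\mathbb R_+u''$.

For each $j$, insert a copy of this group at the station $(e_j,s_j)$. Its first vertex carries exactly the fold triple. Its other two vertices are admissible by (A2). Add all these spokes to the outer network by Lemma 4, taking the anchors in the direction $u_0$ close to $q$. This completes $\Gamma$ and its flow, which we denote by $\mathbf F^0$.

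Let $h_j$ be the function $h$ at the $j$th fold vertex, viewed as a function of the flow. Put
$$\nu_j(w)=dh_j(\Lambda\,\delta b(w)).$$
Then $\nu_j$ can be made arbitrarily close to $\nu_{e_j,s_j}$. To see this, choose the anchors close to $q$, then $T$ small, then $\varepsilon$ small. The response of the old spokes changes arbitrarily little. The force variations of the new spokes tend to zero by (8). The direction of a spoke with anchor $q_j$ varies by $\xi_w(q_j)^\perp/|q_j|$. Since $h(F,u,\varepsilon)$ is smooth up to $\varepsilon=0$, the chain rule gives (10) in the limit.

We may therefore assume that
$$\hat G(I,w)=\sum_j\varsigma_j\big(I_{e_j}+\nu_j(w)+c_j\big)^{3/2}\quad\text{represents }X.\tag{11}$$

Finally, we can add any number of further strings of very small tension, without spokes, by Lemma 4(a), and erase their bivalent vertices. This preserves (11). Each string raises the first Betti number of the outer network by one. So the sum of the first Betti numbers of the two graphs can be any sufficiently large integer $g$.

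For spoke forces $b$ in $\mathbb E$ near the given ones, steerability provides a smooth family of outer networks. Fix the $m_e$ of the network for $b$, and move its ray forces to $w\in S$. Let $\mathfrak b(b;w)$ be the resulting spoke forces. Thus $\mathfrak b(b;0)=b$, and at the given spoke forces $\partial_w\mathfrak b=\delta b$.

### Step 4. Gluing the inner graph

Place the block of Lemma 1 at every fold vertex of $\Gamma$. Place a triunduloid block parametrized by its forces at each other vertex. Apply Proposition 2 with
$$N_e=\lceil Nm_e+\sqrt N\rceil,\qquad N\to\infty.$$
Condition (S) holds because the three directions at each vertex are distinct.

We first rewrite (3). Extend all functions smoothly off the hypersurfaces $z_j^2=h_j$. The linear map $(F_\alpha)\mapsto(F_\alpha+F_\beta)_e$ on the balanced vertex triples is onto, since $\Gamma$ is connected and has a ray. Its kernel is the space of flows. So the first equations in (3) can be solved, leaving as coordinates the $z_j$ and a flow $\mathbf F$.

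We take $\mathbf F$ to be a fixed linear projection of $(\tilde F_\alpha)$ onto the flows, chosen to retain the spoke forces whenever they sum to zero. By (F1), the spoke forces of $\mathbf F$ are then exactly the end forces of the glued surface, whenever (3) holds.

Eliminating the $x_v$ leaves
$$z_j^2=h_j(\mathbf F)+O(e^{-c\sqrt N}),\qquad N\,C_N(\mathbf F)+D(\mathbf F,z)=O(e^{-c\sqrt N}).\tag{12}$$
The errors have these bounds in every $C^r$ norm. The second equation takes values in the dual of $H=H_1(\Gamma;\mathbb R^3)$. For $\sigma\in H$, with $\sigma_\alpha$ its outward value on the half-edge $\alpha$,
$$\langle C_N(\mathbf F),\sigma\rangle=\sum_e\frac{N_e}N\,Z(F_e)\cdot\sigma_e,\qquad\langle D,\sigma\rangle=\sum_\alpha p_\alpha\cdot\sigma_\alpha .$$

As $N\to\infty$, $C_N$ converges smoothly to the map $C$ with coefficients $m_e$. By (9), $C(\mathbf F^0)=0$. The restriction of $dC$ to $H$ is positive definite, since each edge of $\Gamma_0$ contains a segment with $m_e>0$. By Lemma 1, at $(\mathbf F^0,0)$,
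$$\langle\partial_{z_j}D,\sigma\rangle=a\,dh_j(\sigma)=a\,\ell_\varepsilon\cdot\sigma_{e_j}.\tag{13}$$
The constant $a\ne0$ is the same for all $j$, because all fold vertices use the same block.

*Absorbing the rounding errors.* Let $\beta_j$ be a flow supported on the spoke of the $j$th fold vertex, the next spoke, and the segment between them. Take its value to lie in $\Pi$ and to be perpendicular to $u_\varepsilon$. That segment has $m=0$, so $dC(\beta_j)=0$. We can normalize so that $dh_i(\beta_j)=\delta_{ij}$.

Thus $(C,(h_j))$ is a local diffeomorphism on $\mathbf F^0+H+\operatorname{span}(\beta_j)$. Divide the second equation of (12) by $N$. The inverse function theorem gives an exact solution $(\mathbf F_N,0)$ of (12) in this affine space, with $\mathbf F_N\to\mathbf F^0$.

*Rescaling.* Fix $\eta>0$, and put $\rho=\eta/N$ and $\beta=\sum c_j\beta_j$. Let $b_N$ be the spoke forces of $\mathbf F_N+\rho^2\beta$. They lie in $\mathbb E$, because elements of $H$ vanish on spokes.

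We add to (12) the condition that the spoke forces equal $\mathfrak b(b_N;\rho^2w)$. Equivalently, we substitute
$$\mathbf F=\mathbf F_N+\rho^2(\beta+\sigma)+\Lambda\big(\mathfrak b(b_N;\rho^2w)-b_N\big),\qquad z=\rho\hat z,\qquad\sigma\in H.$$
Subtract from (12) its value at $(\mathbf F_N,0)$. Divide the first equations by $\rho^2$ and the second by $\rho$. By (13), as $N\to\infty$ the system converges in $C^\infty_{\rm loc}$ to
$$\hat z_j^2=\ell_\varepsilon\cdot\sigma_{e_j}+\nu_j(w)+c_j,\qquad
\eta\,dC\big(\sigma+\Lambda\,\delta b(w)\big)+a\sum_j\hat z_j\,dh_j|_H=0.\tag{14}$$

Write $\sigma=I\ell_\varepsilon/|\ell_\varepsilon|^2+\sigma'$, with $I\in H_1(\Gamma_0;\mathbb R)$ and $\sigma'\in H_1(\Gamma_0;\ell_\varepsilon^\perp)$. Near the component in (11), solve the first equations of (14) by
$$\hat z_j=\varsigma_j\big(I_{e_j}+\nu_j(w)+c_j\big)^{1/2}.$$
Test the second equation against $H_1(\Gamma_0;\ell_\varepsilon^\perp)$. The terms $dh_j$ vanish there. By positive definiteness, this determines $\sigma'$ as a linear function of $(I,w)$, independent of $\eta$. What remains is
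$$\tfrac23a\,\partial_I\hat G(I,w)+\eta\,\mathcal L(I,w)=0,$$
where $\mathcal L$ is a fixed linear map.

By (11), the system (14) represents $X$ for small $\eta$. Fix such an $\eta$, and then fix $N$ so large that the exact rescaled system also represents $X$.

The solutions on this component are in particular regular solutions of (3). By Proposition 2 they lie in a block $Y_{\rm in}$ of genus $b_1(\Gamma)$. Let $b(y)$ denote the forces of $y\in Y_{\rm in}$. Undoing the scaling of $w$, we have proved that
$$b(y)=\mathfrak b(b_N;w),\qquad(y,w)\in Y_{\rm in}\times S,\tag{15}$$
represents $X$. This equation takes values in the space of spoke forces with sum zero.

### Step 5. Gluing the outer network

Take the outer network with spoke forces $b_N$. Place $Y_{\rm in}$ at the hub, and triunduloid blocks parametrized by their forces at the other vertices. Apply Proposition 2 with $N_e=\lceil Rm_e\rceil$ and $R\to\infty$, taking for $U$ a small neighborhood of the compact set given by (15). Condition (S) holds at the hub because the anchors are distinct, and elsewhere because the directions are distinct.

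Add the three equations requiring the forces $\tilde F_i$ on the $k$ rays to lie in the slice $S$. Divide all positions by $R$. As $R\to\infty$, the system converges smoothly to the equilibrium equations (7) of the network, with ray forces in $S$ and hub forces $b(y)$.

First treat the hub forces as free variables with sum zero. The equations are then regular, by invertibility of the graph Laplacian modulo translations. Their solutions are parametrized by $w$, with hub forces $\mathfrak b(b_N;w)$. Substituting $b(y)$ for the hub forces therefore gives (15), with the same regular solutions.

So for all large $R$ the exact system represents $X$. By Proposition 2 and the choice of slice, this copy of $X$ maps diffeomorphically onto an open set of nondegenerate surfaces in $\mathcal M_{g,k}$. The image is compact and connected, so it is a connected component.

On this component the diameter of the set of umbilics is comparable to $R$. Letting $R\to\infty$ gives infinitely many distinct components. ∎

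The proof shows two more facts that we now use. On each of these components $|F_1|$ is a Morse function, and the surfaces lie in blocks.

## 7. Proof of Theorem B

Let $X\subset\mathcal M_{g,k}$ be a component constructed above, for instance a sphere of dimension $d=3k-6$. We produce singular points in $\mathcal M_{2g,2k-2}$.

Choose coordinates $x$ on a small ball in $X$, centered at a nondegenerate maximum of $s=|F_1|$. Let $Y$ be the block of all rotations of these surfaces. Apply Proposition 2 to two copies of $Y$, joined along their first ends $\alpha,\beta$ by one edge with $N$ periods. The second equation in (3) merely determines the relative translation. So we must solve $\tilde F_\alpha+\tilde F_\beta=0$. This equation is invariant under rotations and under the interchange of the two copies.

The locus where $F_\alpha$ and $F_\beta$ are antiparallel is cut out regularly. Modulo rotations it has coordinates $(x,x',\theta)$, where $\theta$ is the signed dihedral angle about $F_\alpha$ between the second forces of the two copies. The interchange reverses both the order of these forces and the axis. It therefore acts by
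$$(x,x',\theta)\mapsto(x',x,\theta).$$

The locus where $\tilde F_\alpha$ and $\tilde F_\beta$ are antiparallel converges smoothly to this one. Identify the two equivariantly, by nearest-point projection for an invariant metric. One equation remains:
$$\Psi_N(x,x',\theta):=|\tilde F_\alpha|-|\tilde F_\beta|=0.$$
Here $\Psi_N\to s(x)-s(x')$ smoothly, and
$$\Psi_N(x',x,\theta)=-\Psi_N(x,x',\theta)\quad\text{exactly}.$$

For large $N$ and each $\theta$, the function $\Psi_N(\cdot,\cdot,\theta)$ has a unique critical point near $(0,0)$. It is nondegenerate, of signature $(d,d)$. By uniqueness it is fixed by the interchange, so its critical value is zero. By the Morse lemma with parameters, the solution set is locally
$$Q=\{(\zeta,\zeta')\in\mathbb R^d\times\mathbb R^d:|\zeta|=|\zeta'|\}\times\mathbb R .$$
By Proposition 2, a compact neighborhood of the origin in $Q$ embeds in $\mathcal M_{2g,2k-2}$. In its interior, away from the line $\zeta=\zeta'=0$, the embedding is an open map. Let $\Sigma$ be the image of the origin.

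Suppose the moduli space is a topological manifold near $\Sigma$. Its dimension must be $2d$. Take a small open ball $B$ about $\Sigma$ that misses the image of the frontier of the compact neighborhood. Removing the image of the line leaves $B$ connected, since $2d\ge3$. In the remaining set, the image of $Q$ is nonempty, open and closed. Hence the image of $Q$ contains $B$, and $Q$ is a manifold at the origin.

This is impossible. The cone has link $S^{d-1}\times S^{d-1}$, so $Q$ has nonzero local homology at the origin in degree $d+1<2d$.

Thus the moduli space is not a manifold at $\Sigma$. Since $\Sigma$ has two independent end forces, rigid motions act freely near it, with a slice. So $\widehat{\mathcal M}_{2g,2k-2}$ is not a smooth manifold at $\Sigma$ either, and $\Sigma$ is degenerate by (F2).

Moreover, the analytic map in (F2) is not identically zero. Choose an element of the kernel on which its lowest-order homogeneous term is nonzero. This is a Jacobi field of at most linear growth that is not tangent to any curve in $\widehat{\mathcal M}_{2g,2k-2}$. ∎

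## 8. Proof of Theorem C

Let $\mu(s)$ be the length of one period of the unduloid with force $s$, measured in the flat conformal metric of circumference $2\pi$. It tends to infinity as $s\to0$, because the necks pinch. Fix a small $f$, and choose $0<s_1<s_2<f$ with $\mu(s_1)>\mu(s_2)$.

Triples of forces with lengths $(f,f,s)$, $s\in[s_1,s_2]$, are admissible. Choose a smooth branch of triunduloids over a neighborhood of these triples. Glue two copies along their third ends with $N$ periods.

The gluing equations are regular. Modulo rotations, their solutions have as coordinates the four end necksizes, the middle force $s$, and the twist angle $\theta$. Fix all four end forces to have length $f$. For each large $N$ we obtain a map
$$[s_1,s_2]\times S^1\to\mathcal M_{0,4}$$
with constant asymptotic necksizes.

On each triunduloid, choose a Möbius coordinate that vanishes at the third puncture and is asymptotic there to the conformal coordinate of the unduloid. Call these coordinates $\zeta,\zeta'$. By (F1) and the estimates in §3, the glued surface is $(1+O(e^{-cN}))$-quasiconformal to the four-punctured sphere obtained by the identification
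$$\zeta\zeta'=\exp(-N\mu(s)+i\theta).$$

A suitable cross-ratio of that sphere equals the right side times $c(s)(1+o(1))$, with $c(s)$ continuous and nonzero. The quasiconformal error moves the cross-ratio by hyperbolic distance $O(e^{-cN})$ in $\mathbb C\setminus\{0,1\}$. It therefore changes its logarithm by $O(Ne^{-cN})$. So the cross-ratio of the CMC surface is
$$\lambda_N(s,\theta)=c(s)\,e^{-N\mu(s)+i\theta}\,(1+o(1)),$$
uniformly in $(s,\theta)$.

Fix a large constant $C_0$, and let $\Theta$ be large. Suppose that
$$N\mu(s_2)+C_0<\Theta<N\mu(s_1)-C_0.$$
Then the curves $\lambda_N(s_1,\cdot)$ and $\lambda_N(s_2,\cdot)$ have winding numbers $0$ and $1$ about $e^{-\Theta}$. So $\lambda_N$ takes the value $e^{-\Theta}$. The number of such $N$ grows linearly with $\Theta$.

One surface can arise from only boundedly many $N$. Indeed, its flux through the middle tube determines $s$ up to an exponentially small error, and its two clusters of umbilics are at distance $NP(s)+O(1)$. Hence the fibre of $\Phi$ with cross-ratio $e^{-\Theta}$ and the chosen necksizes contains at least $c'\Theta$ points, for some $c'>0$ independent of $\Theta$. ∎

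## References

- [ACGK] M. Abouzaid, S. Courte, S. Guillermou, T. Kragh, *Twisted generating functions and the nearby Lagrangian conjecture*, arXiv:2011.13178.
- [Cy] G. Cybenko, *Approximation by superpositions of a sigmoidal function*, Math. Control Signals Systems 2 (1989).
- [EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.
- [Gi] E. Giroux, *Formes génératrices d'immersions lagrangiennes dans un espace cotangent*, Lecture Notes in Math. 1416 (1990).
- [GKKRS] K. Große-Brauckmann, N. Korevaar, R. Kusner, J. Ratzkin, J. Sullivan, *Coplanar k-unduloids are nondegenerate*, Int. Math. Res. Not. (2009); arXiv:0712.1865.
- [GKS1] K. Große-Brauckmann, R. Kusner, J. Sullivan, *Triunduloids: embedded constant mean curvature surfaces with three ends and genus zero*, J. Reine Angew. Math. 564 (2003).
- [GKS2] K. Große-Brauckmann, R. Kusner, J. Sullivan, *Coplanar constant mean curvature surfaces*, Comm. Anal. Geom. 15 (2007).
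- [JP] M. Jleli, F. Pacard, *An end-to-end construction for compact constant mean curvature surfaces*, Pacific J. Math. 221 (2005).
- [Kap] N. Kapouleas, *Complete constant mean curvature surfaces in Euclidean three-space*, Ann. of Math. 131 (1990).
- [KM] M. Kapovich, J. Millson, *Universality theorems for configuration spaces of planar linkages*, Topology 41 (2002).
- [KKR] N. Korevaar, R. Kusner, J. Ratzkin, *On the nondegeneracy of constant mean curvature surfaces*, Geom. Funct. Anal. 16 (2006).
- [KKS] N. Korevaar, R. Kusner, B. Solomon, *The structure of complete embedded surfaces with constant mean curvature*, J. Differential Geom. 30 (1989).
- [KMP] R. Kusner, R. Mazzeo, D. Pollack, *The moduli space of complete embedded constant mean curvature surfaces*, Geom. Funct. Anal. 6 (1996).
- [Ku] R. Kusner, *Conformal structures and necksizes of embedded constant mean curvature surfaces*, arXiv:math/0207160.
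- [La] F. Latour, *Transversales lagrangiennes, périodicité de Bott et formes génératrices pour une immersion lagrangienne dans un cotangent*, Ann. Sci. École Norm. Sup. 24 (1991).
- [Ma] R. Mazzeo, *Recent advances in the global theory of constant mean curvature surfaces*, arXiv:math/0209330.
- [MPP] R. Mazzeo, F. Pacard, D. Pollack, *The conformal theory of Alexandrov embedded constant mean curvature surfaces in $\mathbb R^3$*, arXiv:math/0110099.
- [R] J. Ratzkin, *An end-to-end gluing construction for surfaces of constant mean curvature*, Ph.D. thesis, University of Washington, 2001.
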